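# Sharp improving, sparse and weak-type bounds for the discrete spherical maximal function

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge5$ we determine all exponents, endpoints included, for which the discrete spherical maximal function on $\mathbb Z^d$ satisfies a scale-free $\ell^p\to\ell^r$ estimate or a sparse bound. The range is strictly larger than the one conjectured to be sharp by Kesler, Lacey and Mena. We also prove the weak-type estimate at $p=d/(d-2)$. Following an idea of Koh, Lee and Pham, we obtain the underlying point–sphere incidence bounds from Fourier restriction.

## 1. Introduction

Throughout, $d\ge5$ and $N\in\{1,2,4,\dots\}$. For $\lambda\in\mathbb N$, let $A_\lambda f(x)$ be the average of $f$ over $\{y\in\mathbb Z^d:|x-y|^2=\lambda\}$. Put
$$M_Nf=\max_{N^2\le\lambda<4N^2}|A_\lambda f|,\qquad Mf=\sup_N M_Nf,$$
$$p_0=\frac d{d-2},\qquad r_0=\frac{dp_0}2=\frac d2+p_0 .$$

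Write $\langle f\rangle_{S,p}=(|S|^{-1}\sum_S|f|^p)^{1/p}$. A family $\mathcal S$ of cubes is *sparse* if its members $S$ have pairwise disjoint subsets of size at least $\frac12 5^{-d}|S|$. We say that $M$ has a *$(p,q)$-sparse bound* if, for all finitely supported $f,g$, some sparse family satisfies
$$\sum_x Mf(x)|g(x)|\le C\sum_{S\in\mathcal S}|S|\langle f\rangle_{S,p}\langle g\rangle_{S,q},$$
with $C$ independent of $f$ and $g$.

### Previous results

In $\mathbb R^d$, the $L^p\to L^r$ range of the local spherical maximal function was found, up to its boundary, by Schlag [S] and Schlag–Sogge [SS]. The corresponding sparse range is due to Lacey [L].

In $\mathbb Z^d$, Magyar, Stein and Wainger [MSW] proved that $M$ is bounded on $\ell^p$ exactly when $p>p_0$. Ionescu [I] proved restricted weak type at $p_0$. Hughes [H] proved the scale-free restricted weak-type $(p_0,p_0')$ estimate for $M_N$. Kesler [K1, K2] obtained improving and sparse bounds, and found the necessary conditions (2) below.

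To my knowledge, the best previous range is that of Kesler, Lacey and Mena [KLM]. They proved $(p,r')$-sparse bounds when $(1/p,1/r')$ is interior to the polygon with vertices
$$(0,1),\quad \Big(\tfrac{d-2}d,\tfrac2d\Big),\quad\Big(\tfrac{d-2}d,\tfrac{d-2}d\Big),\quad \Big(\tfrac{d^3-4d^2+4d+1}{d^3-2d^2+d-2},\tfrac{d^3-4d^2+6d-7}{d^3-2d^2+d-2}\Big),$$
and a bound for indicator functions at the third vertex. They described this range as conjecturally sharp.

The fixed-radius problem was studied in [H, KL], and sharp estimates were recently obtained by Han and Yang [HY]. Passing from a fixed radius to $M_N$ by summing over radii loses a factor $N^{2/r}$.

### New results

**Theorem 1.** *Let $1\le p<\infty$ and $p\le r\le\infty$. The inequality*
$$\|M_Nf\|_r\le C N^{d/r-d/p}\|f\|_p \tag{1}$$
*holds with $C$ independent of $N$ and $f$ if and only if*
$$p\ge \frac d{d-2}\qquad\text{and}\qquad r\le\frac{dp}2 . \tag{2}$$
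*If $p<r$, then $M$ has a $(p,r')$-sparse bound if and only if (2) holds.*

In the polygon of [KLM] one has
$$\frac rp\le\frac{d^3-4d^2+4d+1}{2d^2-5d+5}<\frac d2,$$
so that polygon is not sharp in any dimension. For $d=5$, the largest ratio $r/p$ increases from $23/15$ to $5/2$.

**Theorem 2.** *$M$ maps $\ell^{d/(d-2)}(\mathbb Z^d)$ boundedly into $\ell^{d/(d-2),\infty}(\mathbb Z^d)$.*

This strengthens Ionescu's theorem. The analogous endpoint statement in $\mathbb R^d$ is false.

Both theorems follow from one inequality. For $f\ge0$, call $(x,N)$ *$p$-good* if
$$\sum_{|y-x|\le R}f(y)^p\le R^d\quad\text{for all }R\ge N.$$
Let $M^{(p)}f(x)$ be the supremum of $M_Nf(x)$ over those $N$ for which $(x,N)$ is $p$-good.

**Theorem 3.** *If $p_0\le p<\infty$ and $f\ge0$ is finitely supported, then*
$$\sum_x\big(M^{(p)}f(x)\big)^{dp/2}\le C_d\sum_yf(y)^p .$$

### Method

Over finite fields, Koh, Lee and Pham [KLP] reversed the usual passage from incidence bounds to restriction estimates. They lift a point $y$ to $(y,|y|^2,1)$, and a sphere $|y-x|^2=\lambda$ to the line $\alpha(-2x,1,|x|^2-\lambda)$. An incidence count then becomes a Fourier transform summed along lines, to which restriction estimates apply. They also observe that, for small families of spheres, one gains by estimating the interactions between spheres directly.

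We carry out this plan in $\mathbb Z^d$, where a level set of $M1_E$ is a family of rich spheres with arbitrary radii. Section 3 uses restriction to the lattice paraboloid. Section 4 treats small families by a Kővári–Sós–Turán type count. Section 5 shows that the two bounds together cover all cases.

The reduction to residue classes in Lemma 5 is modelled on [MSW]. The absorption and divisor-moment arguments in Lemma 6 follow [KLM] and [B].

## 2. Notation and standard tools

Let $e(t)=e^{2\pi it}$, and let $B(x,R)$ be the closed Euclidean ball. Dyadic cubes $P$ are half-open, with side $\ell(P)\in\{1,2,4,\dots\}$. Thus $|P|$ is both the volume and the number of lattice points. The concentric dilate is written $5P$. If $N\le\ell(P)$, then $M_Nf$ on $P$ depends only on $f1_{5P}$. Implicit constants depend on $d$ and on fixed exponents, and $\varepsilon>0$ is arbitrarily small.

For a finite $E\subset\mathbb Z^d$ and $\delta>0$, call $(x,N)$ *$\delta$-admissible* if
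$$|E\cap B(x,R)|\le\delta R^d\quad\text{for all }R\ge N .$$
Put $C_0=(3\sqrt d)^d$. For an admissible pair,
$$|E\cap P|\le C_0\delta|P|\quad\text{whenever }\ell(P)\ge N\text{ and }P\cap B(x,4N)\neq\emptyset. \tag{3}$$

We use the classical estimate $\#\{y\in\mathbb Z^d:|y|^2=\lambda\}\approx\lambda^{d/2-1}$, the $\ell^2$-boundedness of $M$ [MSW], and the following two facts.

**Restriction to the paraboloid** (Bourgain–Demeter [BD]; for this form without an $\varepsilon$-loss, see [KV]). If $s>2(d+2)/d$, $E\subset[0,N)^d\cap\mathbb Z^d$ and $G(\alpha,z)=\sum_{y\in E}e(\alpha|y|^2+z\cdot y)$, then
$$\|G\|_{L^s(\mathbb T^{d+1})}^s\lesssim N^{ds/2-d-2}|E|^{s/2}. \tag{4}$$

**Sampling.** Let $G$ be a trigonometric polynomial on $\mathbb T^n$ of degree $O(B_j)$ in the $j$th variable, where $B_j\ge1$. If a finite sequence $(\zeta_m)$ has $O(\mu)$ terms in every box with sides $1/B_1,\dots,1/B_n$, then
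$$\sum_m|G(\zeta_m)|^s\lesssim\mu B_1\cdots B_n\|G\|_s^s. \tag{5}$$
This follows by reproducing $G$ with a de la Vallée Poussin kernel and applying Jensen's inequality.

## 3. Incidences from restriction

Fix $s$ with $2(d+2)/d<s<(d+2)/2$. Fix a smooth $w$ with $1_{B(0,2)}\le w\le 1_{B(0,3)}$, and define
$$U_{N,\alpha}f(x)=N^{-d}\sum_yf(y)\,w\Big(\frac{x-y}N\Big)e(\alpha|x-y|^2).$$
For $L\in\{1,2,4,\dots\}$ put
$$\mathfrak M_N(L)=\bigcup_{q\le L}\ \bigcup_{(a,q)=1}\Big\{\alpha\in\mathbb T:\Big|\alpha-\frac aq\Big|\le\frac L{qN^2}\Big\},$$
$$J_{N,L}f(x)=N^2\int_{\mathfrak M_N(2L)\setminus\mathfrak M_N(L)}|U_{N,\alpha}f(x)|\,d\alpha .$$
We have $|\mathfrak M_N(L)|\lesssim L^2/N^2$. By Dirichlet's theorem, $\mathfrak M_N(L)=\mathbb T$ for $L\ge N$, so $J_{N,L}=0$ in that case.

**Lemma 4 (one scale).** *If $|E\cap P|\lesssim\delta N^d$ for every dyadic cube $P$ of side $N$, then*
$$\|J_{N,L}1_E\|_s^s\lesssim L^{2s-d-2}\delta^{s/2-1}|E|.$$

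*Proof.* Assume $L<N$. By bounded overlap and translation, we may assume $E\subset[0,N)^d$, so only $|x|\lesssim N$ matters. With $G$ as in (4), Fourier inversion for $w$ gives
$$|U_{N,\alpha}1_E(x)|\le N^{-d}\int_{\mathbb R^d}|\widehat w(\xi)|\,|G(\alpha,-2\alpha x-\xi/N)|\,d\xi .$$

Fix $\alpha\notin\mathfrak M_N(L)$. Choose coprime $a,q$ with $q\le N$ and $\theta=|q\alpha-a|\le1/N$. Then $q>L$ or $\theta>L/N^2$.

Consider integer pairs $(h,b)$ with $|h|\lesssim N$ and $|h\alpha-b|\le1/N$. The integer
$$ha-bq=q(h\alpha-b)-h(q\alpha-a)$$
takes $O(1)$ values. Pairs giving the same value differ by multiples of $(q,a)$. Hence the number of pairs is
$$\lesssim1+\min\{N/q,\ 1/(N\theta)\}\lesssim N/L .$$

Applying this to differences in each coordinate, we see that every cube of side $1/N$ in $\mathbb T^d$ contains $O((N/L)^d)$ of the points $-2\alpha x-\xi/N$. Now use (5) in $z$, integrate in $\alpha$, and use (4):
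$$N^2\int_{\mathbb T\setminus\mathfrak M_N(L)}\sum_x|U_{N,\alpha}1_E(x)|^s\,d\alpha\lesssim L^{-d}N^{2+2d-ds}\|G\|_s^s\lesssim L^{-d}\delta^{s/2-1}|E|.$$
Hölder's inequality on $\mathfrak M_N(2L)$ contributes the remaining factor $L^{2(s-1)}$. ∎

**Lemma 5 (all scales).** *Given a finite set $E$, $\delta>0$ and dyadic $L$, there is a function $V_L\ge0$ with*
$$\|V_L\|_s^s\lesssim L^{2s-d-2}\log(2L)\,\delta^{s/2-1}|E|$$
*such that $J_{N,L}1_E(x)\le V_L(x)+O(L^{3-d}\delta)$ for every $\delta$-admissible pair $(x,N)$.*

*Proof.* **Step 1: decomposition.** Put $\Lambda=(2L)^d$. Take the maximal dyadic cubes with $\ell(P)\ge\Lambda$ and $|E\cap P|>C_0\delta|P|$. Complete them to a partition $\mathcal P$ of $\mathbb R^d$ using dyadic cubes of side $\Lambda$. Every $P\in\mathcal P$ satisfies $|E\cap P|\lesssim\delta|P|$. If $(x,N)$ is admissible and $N\ge\Lambda$, then by (3) no $P\in\mathcal P$ with $\ell(P)>N$ meets $B(x,4N)$.

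For $N\ge\Lambda$, call $P\in\mathcal P$ *$N$-small* if $\ell(P)\le N/\Lambda$, and *$N$-medium* if $N/\Lambda<\ell(P)\le N$. Let $E_N'$ and $E_N$ be the parts of $E$ in small and medium cubes, respectively. For $N<\Lambda$, let $E'_N=\emptyset$, and let $E_N$ be the part of $E$ in those dyadic cubes of side $N$ where $E$ has density at most $C_0\delta$.

For admissible $(x,N)$ we then have
$$J_{N,L}1_E(x)\le J_{N,L}1_{E_N}(x)+J_{N,L}1_{E'_N}(x).$$
Lemma 4 applies to each $E_N$, and $\sum_N|E_N|\lesssim\log(2L)|E|$. So $(\sum_N(J_{N,L}1_{E_N})^s)^{1/s}$ is an acceptable contribution to $V_L$. It remains to treat $E_N'$ for $N\ge\Lambda$.

**Step 2: a Euclidean maximal estimate.** Let
$$\phi_t(z)=w(z)e(t|z|^2),\qquad \phi_{t,N}(z)=N^{-d}\phi_t(z/N),\qquad T=1+|t|.$$
For a fixed test function $b$, the Fourier transform of $b(z)e(t|z|^2)$ is $O(T^{-d/2})$. Taking $b=w,\ z_jw,\ \partial_jw$ gives
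$$|\widehat{\phi_t}(\xi)|+|\nabla\widehat{\phi_t}(\xi)|+T^{-1}|\xi||\widehat{\phi_t}(\xi)|\lesssim T^{-d/2}.$$
Consequently
$$\big|\widehat{\phi_t}(\xi)-\widehat{\phi_t}(0)e^{-\pi|\xi|^2}\big|\lesssim T^{-d/2}\min\{|\xi|,1,T/|\xi|\}.$$
Bound the Gaussian part by the Hardy–Littlewood maximal function and the remainder by its square function over dyadic $N$. This proves the case $s=2$ of
$$\Big\|\sup_N|\phi_{t,N}*h|\Big\|_{L^s(\mathbb R^d)}^s\lesssim T^{-d}\log(2T)\|h\|_s^s,\qquad \|\phi_{t,N}*h\|_s^s\lesssim T^{-d}\|h\|_s^s, \tag{6}$$
the second bound being Plancherel's theorem. Interpolation with the trivial $L^\infty$ bounds gives (6) for our $s$.

**Step 3: restriction at rational points.** For $q\le2L$, $a\in(\mathbb Z/q)^\times$ and $u\in(\mathbb Z/q)^d$, let $h_{a,q,u}$ be the function on $\mathbb R^d$ whose value on $P\in\mathcal P$ is
$$|P|^{-1}\sum_{y\in E\cap P}e(a|u-y|^2/q).$$
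Since $q\le\ell(P)$, the points $(a/q,-2au/q)$ have $O(1)$ terms in each box with sides $\ell(P)^{-2},\ell(P)^{-1},\dots,\ell(P)^{-1}$. Translate $P$ to the origin, which only permutes the residues $u$, and apply (5) and (4). On $P$ this gives
$$\sum_{a,q,u}|h_{a,q,u}|^s\lesssim(|E\cap P|/|P|)^{s/2}.$$
Therefore
$$\sum_{a,q,u}\|h_{a,q,u}\|_s^s\lesssim\delta^{s/2-1}|E|. \tag{7}$$

**Step 4: the small cubes.** Each $\alpha\in\mathfrak M_N(2L)\setminus\mathfrak M_N(L)$ equals $a/q+t/N^2$ with $q\le2L$ and $t\in\mathcal T_q$. Here $\mathcal T_q$ is defined by $|t|\le2L/q$, together with $|t|>L/q$ if $q\le L$. This set is independent of $N$, and $T\approx L/q$ on it.

Let $(x,N)$ be admissible, $x\equiv u\pmod q$, and $z\in x+[0,q)^d$. Write $h=h_{a,q,u}$, and let $h_N'$ and $h_N$ be its restrictions to the $N$-small and $N$-medium cubes. If $y,y'$ lie in the same small cube $P$, then, since $q\le\ell(P)\le N/\Lambda$,
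$$|\phi_{t,N}(x-y)-\phi_{t,N}(z-y')|\lesssim N^{-d}L/\Lambda .$$
Only cubes meeting $B(x,4N)$ contribute, and these contain $O(\delta N^d)$ points of $E$. Averaging over $y'\in P$ and summing over $y$ gives
$$U_{N,a/q+t/N^2}1_{E_N'}(x)=\phi_{t,N}*h_N'(z)+O(L\delta/\Lambda). \tag{8}$$

Cubes of side greater than $N$ do not meet $B(z,3N)\subset B(x,4N)$. Thus $|\phi_{t,N}*h_N'(z)|$ is at most
$$\Phi(z)=\sup_{N'}|\phi_{t,N'}*h(z)|+\Big(\sum_{N'\ge\Lambda}|\phi_{t,N'}*h_{N'}(z)|^s\Big)^{1/s}.$$
Each cube is medium for $O(\log 2L)$ scales, so (6) gives $\|\Phi\|_s^s\lesssim T^{-d}\log(2L)\|h\|_s^s$.

Let $W_{a,q,t}(x)$ be the average over $x+[0,q)^d$ of the function $\Phi$ belonging to $u=x\bmod q$. For each $u$, these cubes tile $\mathbb R^d$. Since $qT\approx L$,
$$\|W_{a,q,t}\|_s^s\lesssim L^{-d}\log(2L)\sum_u\|h_{a,q,u}\|_s^s .$$

Put $W=\sum_{q,a}\int_{\mathcal T_q}W_{a,q,t}\,dt$. As $\sum_{q,a}|\mathcal T_q|\lesssim L^2$, (8) yields
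$$J_{N,L}1_{E_N'}(x)\le W(x)+O(L^{3-d}\delta).$$
Finally, $\sum_{q,a}|\mathcal T_q|^{s'}\lesssim\sum_{q\le2L}q(L/q)^{s'}\lesssim L^2$, because $s'<2$. The inequalities of Minkowski and Hölder, with (7), give
$$\|W\|_s^s\lesssim L^{2(s-1)-d}\log(2L)\,\delta^{s/2-1}|E|. \qquad ∎$$

**Lemma 6 (major arcs).** *If $\delta\le1$, $(x,N)$ is $\delta$-admissible, and $L\le N/4$ is dyadic, then*
$$M_N1_E(x)\lesssim L^{1+\varepsilon}\delta^{1-\varepsilon}+\sum_{L'\ge L\text{ dyadic}}J_{N,L'}1_E(x).$$

*Proof.* Choose a smooth $\psi$ with $1_{[-1,1]}\le\psi\le1_{[-2,2]}$, and define on $\mathbb T$
$$\chi(\alpha)=\sum_{q\le L}\sum_{(a,q)=1}\psi\big(qN^2(\alpha-a/q)/L\big).$$
The summands have disjoint supports, so $0\le1-\chi\le1_{\mathbb T\setminus\mathfrak M_N(L)}$. Put $k(n)=\int_{\mathbb T}\chi(\alpha)e(\alpha n)\,d\alpha$. Then $k(0)\le4L^2/N^2\le1/4$.

Let $\tau_L(n)$ count the positive divisors of $n$ that are at most $L$. The Ramanujan sum bound $|\sum_{(a,q)=1}e(an/q)|\le\sum_{m\mid(q,n)}m$ gives
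$$|k(n)|\lesssim N^{-2}L\log(2L)\,\tau_L(n)\qquad(n\ne0).$$

Fix $\lambda\in[N^2,4N^2)$. Write $n_y=|x-y|^2-\lambda$ and $I=\#\{y\in E:n_y=0\}$. Orthogonality gives
$$(1-k(0))I=\sum_{y\in E,\ n_y\ne0}w\Big(\frac{x-y}N\Big)k(n_y)+N^d\int_{\mathbb T}(1-\chi(\alpha))U_{N,\alpha}1_E(x)e(-\alpha\lambda)\,d\alpha .$$
Since $A_\lambda1_E(x)\approx N^{2-d}I$, it suffices to show that
$$N^{-d}\sum_{y\in E\cap B(x,3N),\ n_y\ne0}\tau_L(n_y)\lesssim L^\varepsilon\delta^{1-\varepsilon}. \tag{9}$$

On $B(x,3N)$ we have $|n_y|\le9N^2$, and each value is taken $O(N^{d-2})$ times. For a fixed integer $j\ge1/\varepsilon$, the divisor bound gives
$$N^{-2}\sum_{0<|n|\le9N^2}\tau_L(n)^j\lesssim\sum_{m_1,\dots,m_j\le L}\frac1{\operatorname{lcm}(m_1,\dots,m_j)}\le\sum_{m\le L^j}\frac{\tau_L(m)^j}m\lesssim L^\varepsilon .$$
Hölder's inequality and $|E\cap B(x,3N)|\lesssim\delta N^d$ now give (9). ∎

**Proposition 7.** *For $0<\eta<1$ there is $c_\eta\in(0,1]$ with the following property. Suppose that $0<\beta\le1$ and that $L$ is real with $1\le L\le c_\eta\beta\delta^{\eta-1}$. Then the number of $x$ such that $M_N1_E(x)>\beta$ for some $\delta$-admissible pair $(x,N)$ with $N\ge4L$ is*
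$$\lesssim\delta^{-\varepsilon}\Big(\frac{\delta}{\beta^2L^{d-4}}\Big)^{(d+2)/d}\frac{|E|}\delta .$$

*Proof.* Round $L$ down to a power of two. The hypothesis implies $\delta\le\beta$ and $L\le1/\delta$.

Apply Lemma 6 with $\varepsilon=\eta/2$, and then Lemma 5. The first term of Lemma 6 and the errors of Lemma 5 total $O(L\delta^{1-\eta})=O(c_\eta\beta)$. If $c_\eta$ is small, every $x$ being counted therefore satisfies $\sum_{L'\ge L}V_{L'}(x)\gtrsim\beta$. Since $2s<d+2$, Chebyshev's inequality bounds their number by
$$C\beta^{-s}L^{2s-d-2}\log(2L)\,\delta^{s/2-1}|E| .$$
Take $s$ sufficiently close to $2(d+2)/d$, and use $\beta^{-1},L\le\delta^{-1}$. ∎

## 4. Intersections of several spheres

The next lemma is standard; we include its proof.

**Lemma 8.** *Let $\Sigma$ be a sphere with centre $x\in\mathbb Z^d$ and radius at most $2N$. If $V$ is an affine subspace of dimension $m\ge2$, then $|\Sigma\cap V\cap\mathbb Z^d|\lesssim N^{m-2+\varepsilon}$, uniformly in $\Sigma$ and $V$.*

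*Proof.* Choose $m$ coordinates that parametrize $V$. Fixing $m-2$ of them reduces the claim to $m=2$.

We may assume there are three lattice points in $\Sigma\cap V$. They are not collinear, so their differences yield nonzero orthogonal integer vectors $u,v$, parallel to $V$ and of length $O(N^3)$. A lattice point $y\in\Sigma\cap V$ is determined by the integers $X=(y-x)\cdot u$ and $Y=(y-x)\cdot v$. These satisfy $aX^2+bY^2=n$, where $a=|v|^2$, $b=|u|^2$ and $n$ are fixed positive integers of size $O(N^{O(1)})$.

The number $aX+Y\sqrt{-ab}$ is an algebraic integer of norm $an$ in an imaginary quadratic field. The number of such integers is at most six times the number of divisors of $an$, which is $O(N^\varepsilon)$. ∎

Let $P$ be a dyadic cube of side $N$. Let $F\subset P$ be a nonempty set of lattice points on which $M_N1_E>\beta$, and put
$$n=|E\cap5P|,\qquad\rho=\beta N^{d-2}/n. \tag{10}$$
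For each $x\in F$, choose a sphere centred at $x$, of radius less than $2N$, containing $\gtrsim\rho n$ points of $E\cap5P$. In particular $\rho\lesssim1$.

**Lemma 9.** *There is $C_1=C_1(d)$ such that, for $1\le i\le d-2$,*
$$\rho|F|\ge C_1N^{i-1}\quad\Longrightarrow\quad\beta\lesssim N^\varepsilon(\rho N)^{-i}.$$

*Proof.* Let $m(y)$ count the chosen spheres through $y\in E\cap5P$, and put $I=\sum_ym(y)\gtrsim\rho n|F|$. The points with $m(y)\ge I/(2n)$ account for at least $I/2$ incidences. If $C_1$ is large, these points satisfy $m(y)\ge2N^{i-1}$.

An affine subspace of dimension at most $i-1$ contains at most $N^{i-1}$ lattice points of $P$. So each such $y$ lies on at least $(m(y)/2)^{i+1}$ ordered $(i+1)$-tuples of spheres with affinely independent centres.

The spheres in such a tuple intersect inside an affine subspace of dimension $d-i$. By Lemma 8,
$$\rho n|F|\,(\rho|F|)^i\lesssim I(I/n)^i\lesssim|F|^{i+1}N^{d-i-2+\varepsilon}.$$
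Substitute $\rho n=\beta N^{d-2}$. ∎

Since $\rho\lesssim1$ and $|F|\le N^d$, we may enlarge $C_1$ so that $\rho|F|\ge C_1$ forces $N\ge4$.

## 5. Counting rich spheres

Fix $\kappa=1/(r_0+2)$.

**Proposition 10.** *There is $r_1=r_1(d)\in(0,r_0)$ with the following property. Let $E$ be finite, $\delta>0$ and $0<\beta\le1$. Let $\Omega(E,\delta,\beta)$ be the set of $x$ for which some $N$ satisfies*
$$(x,N)\text{ is }\delta\text{-admissible},\qquad\delta N^d\ge N^\kappa,\qquad M_N1_E(x)>\beta .$$
*Then $|\Omega(E,\delta,\beta)|\lesssim\delta^{d/2-1}\beta^{-r_1}|E|$.*

*Proof.* We cover $\Omega$ by finitely many sets, each obeying this bound with some exponent below $r_0$. Fix a sufficiently small $\eta=\eta(d)>0$, and put
$$L=c_\eta\beta(C_0\delta)^{\eta-1}.$$

If $L<1$, then $\delta\gtrsim\beta^{1/(1-\eta)}$, and the $\ell^2$ bound for $M$ gives
$$|\Omega|\lesssim\beta^{-2}|E|\lesssim\delta^{d/2-1}\beta^{-2-(d/2-1)/(1-\eta)}|E|.$$
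This suffices for small $\eta$, since $d/2+1<r_0$. From now on $L\ge1$, and hence $\delta\le\beta$.

**Scales $N\ge4L$.** By Proposition 7, these contribute at most
$$C\delta^{-O(\eta)}(\delta/\beta)^{(d-3)(d+2)/d}\beta^{-(d+2)/d}\,|E|/\delta .$$
For $d\ge5$, both $(d-3)(d+2)/d-d/2$ and $p_0-(d+2)/d$ are positive. Let $c_0$ be the smaller of them. The contribution is then
$$\lesssim\delta^{c_0-O(\eta)}\,\delta^{d/2-1}\beta^{-r_0}|E|\le\delta^{d/2-1}\beta^{-r_0+c_0/2}|E|,$$
provided $\eta$ is small.

**Scales $N<4L$.** Fix such an $N$ with $\delta N^d\ge N^\kappa$, and a dyadic cube $P$ of side $N$. Let $F$ be the set of $x\in P$ placed in $\Omega$ by this scale, and assume $F\ne\emptyset$. Use the notation (10). Admissibility gives $n\le C_0\delta N^d$.

First consider the cubes with $\rho|F|<C_1$. For these, $|F|\lesssim\beta^{-1}N^{2-d}n$. Also, $\rho\lesssim1$ forces $N^2\gtrsim\beta/\delta$. Summing over $P$ and $N$ gives the acceptable contribution
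$$\lesssim\beta^{-1}|E|\sum_{N^2\gtrsim\beta/\delta}N^{2-d}\lesssim\delta^{d/2-1}\beta^{-d/2}|E|.$$

Now suppose that $\rho|F|\ge C_1$. We claim that, for some $c=c(d)\in(0,1)$,
$$X:=|F|\rho^{d/2}\beta^{p_0}\lesssim N^\varepsilon n^{-c}. \tag{11}$$
Since $n\lesssim N^d$, a bound for $X$ by a fixed negative power of $N$ also suffices.

Apply Proposition 7 with $(E\cap5P,\ n/N^d,\ N/4)$ in place of $(E,\delta,L)$. Every pair $(x,N)$ is admissible for these data. The numerical hypothesis holds because $1\le N/4<L$ and $n/N^d\le C_0\delta$. As $n\ge1$, we obtain
$$|F|\lesssim N^{4/d+\varepsilon}(\rho\beta)^{-(d+2)/d}.$$
With $D=d^2-2d-4\ge11$, this says that
$$X\lesssim N^\varepsilon Y^{4/d},\qquad Y:=N\rho^{D/8}\beta^{1/(d-2)}. \tag{12}$$
Put $\nu=\frac8D\big(1-\frac1{4d}\big)<\frac8{11}$. There are three cases.

*Case 1: $\rho|F|\ge C_1N^{d-3}$.* Lemma 9 with $i=d-2$ gives $\beta\lesssim N^\varepsilon(\rho N)^{2-d}$. Hence
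$$Y\lesssim N^\varepsilon\rho^{D/8-1},\qquad n\lesssim N^\varepsilon\rho^{1-d}.$$
The second bound says $\rho\lesssim N^\varepsilon n^{-1/(d-1)}$. Since $D>8$, (12) implies (11).

*Case 2: $\rho\le N^{-\nu}$.* Lemma 9 with $i=1$ gives
$$Y\lesssim N^{\varepsilon+1-\frac1{d-2}}\rho^{\frac D8-\frac1{d-2}}\le N^{\varepsilon+\frac1{4d}-\frac{1-\nu}{d-2}}.$$
The exponent is negative for small $\varepsilon$, because $1-\nu>3/11$. Again (11) follows from (12).

*Case 3: $\rho>N^{-\nu}$ and $\rho|F|<C_1N^{d-3}$.* Choose $1\le i\le d-3$ with $C_1N^{i-1}\le\rho|F|<C_1N^i$. Lemma 9 gives
$$X\lesssim N^{i+\varepsilon}\rho^{d/2-1}(\rho N)^{-ip_0}=N^\varepsilon B_i,\qquad B_i:=\rho^{(d-2)/2}(N^2\rho^d)^{-i/(d-2)} .$$
We have $B_0\lesssim1$. Since $4(d-3)\ge8$ and $8-\nu D=2/d$,
$$B_{d-3}=\big(\rho^DN^{4(d-3)}\big)^{-1/(2d-4)}\le N^{-1/(d(d-2))}.$$
Now $B_i=B_0^{1-i/(d-3)}B_{d-3}^{i/(d-3)}$ and $i\ge1$. This completes the proof of (11).

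Insert (10) into (11), and use $n\lesssim\delta N^d$ and $\delta N^d\ge N^\kappa$:
$$|F|\lesssim N^\varepsilon n^{-c}(n/N^d)^{d/2-1}\beta^{-r_0}n\lesssim N^{\varepsilon-c\kappa}\delta^{d/2-1}\beta^{-r_0}n .$$
Take $\varepsilon=c\kappa/2$, and sum over $P$ and $N$. Every scale involved satisfies $N^d\ge1/\delta\ge1/\beta$. The total is therefore
$$\lesssim\delta^{d/2-1}\beta^{-r_0+c\kappa/(2d)}|E|. \qquad ∎$$

## 6. Proofs of the theorems

### Proof of Theorem 3

Jensen's inequality gives $M^{(p)}f\le\big(M^{(p_0)}(f^{p/p_0})\big)^{p_0/p}$. It therefore suffices to treat $p=p_0$. At scale $N$, split
$$f=f_N^{\rm hi}+f_N^{\rm lo},\qquad f_N^{\rm hi}=f\,1_{\{f^{p_0}>N^{d-\kappa}\}}.$$

**The high part.** Let $P$ be a dyadic cube of side $N$ containing some $x$ with $(x,N)$ good. Then $\sum_{5P}f^{p_0}\lesssim N^d$. So $m_P:=\max_{5P}f\lesssim N^{d-2}$, and the support of $f_N^{\rm hi}$ has $n\lesssim N^\kappa$ points in $5P$.

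A sphere can contain two of these points only if its centre lies on one of at most $n^2$ bisecting hyperplanes. Each hyperplane contains at most $N^{d-1}$ lattice points of $P$. By the choice of $\kappa$,
$$\sum_{x\in P}(M_Nf_N^{\rm hi}(x))^{r_0}\lesssim\big(N^d+n^{r_0+2}N^{d-1}\big)(N^{2-d}m_P)^{r_0}\lesssim(N^{d-2})^{p_0-r_0}m_P^{r_0}.$$
The sum over all such $P$ and $N$ is
$$\lesssim\sum_{y:\,f(y)>0}f(y)^{r_0}\sum_{N^{d-2}\gtrsim f(y)}(N^{d-2})^{p_0-r_0}\lesssim\sum_yf(y)^{p_0}.$$

**The low part.** Let $H(x)$ be the supremum of $M_Nf_N^{\rm lo}(x)$ over good pairs $(x,N)$. For $k\in\mathbb Z$, put $E_k=\{2^k\le f<2^{k+1}\}$ and $\delta_k=2^{-kp_0}$. Good pairs are $\delta_k$-admissible for $E_k$. For every $j\in\mathbb Z$,
$$f_N^{\rm lo}\le2^j+\sum_{k\ge j,\ \delta_kN^d\ge N^\kappa}2^{k+1}1_{E_k}.$$

Choose $\gamma>0$ with $(1+\gamma)r_1<r_0$. For a sufficiently large constant $C$,
$$\{H>C2^j\}\subset\bigcup_{k\ge j}\Omega\big(E_k,\delta_k,2^{-(1+\gamma)(k-j)}\big).$$
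Since $\delta_k^{d/2-1}=2^{k(p_0-r_0)}$, Proposition 10 gives
$$\sum_xH(x)^{r_0}\lesssim\sum_k2^{kp_0}|E_k|\sum_{j\le k}2^{-(r_0-(1+\gamma)r_1)(k-j)}\lesssim\sum_yf(y)^{p_0}. \qquad ∎$$

### Proof of Theorem 2

By monotone convergence, assume $f\ge0$ is finitely supported. By the weak $(1,1)$ Hardy–Littlewood inequality, there is a set of size $O(\|f\|_{p_0}^{p_0})$ outside which every pair $(x,N)$ is $p_0$-good. Outside this set $Mf=M^{(p_0)}f$. Theorem 3 and Chebyshev's inequality give
$$|\{Mf>1\}|\lesssim\|f\|_{p_0}^{p_0}.$$
Now apply this to $f/t$ for $t>0$. ∎

### Proof of Theorem 1

Assume (2), and let $f\ge0$ be finitely supported.

**The improving bound.** Let $P$ be dyadic of side $N$. Apply Theorem 3 to $f1_{5P}$, normalized so that its $p$th power has sum $N^d$. Then all pairs $(x,N)$ are good, and so
$$\langle M_Nf\rangle_{P,r}\le\langle M_Nf\rangle_{P,dp/2}\lesssim\langle f\rangle_{5P,p}.$$
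Summing over $P$ and using $p\le r$ proves (1).

**The sparse bound.** For a dyadic cube $Q$, put $M_Qf=\max_{N\le\ell(Q)}M_Nf$. Let $\mathcal C(Q)$ consist of the maximal dyadic $Q'\subset Q$ with
$$\langle f\rangle_{5Q',p}>A\langle f\rangle_{5Q,p}.$$
For a large constant $A$, the weak $(1,1)$ inequality gives $\sum_{Q'\in\mathcal C(Q)}|Q'|\le|Q|/2$.

Let $x\in Q$ and $N\le\ell(Q)$. Suppose that the dyadic cube of side $N$ containing $x$ lies in no member of $\mathcal C(Q)$. Then
$$\sum_{B(x,R)\cap5Q}f^p\lesssim\langle f\rangle_{5Q,p}^pR^d\qquad(R\ge N).$$
For $R\le\ell(Q)$, this follows by considering the dyadic cube containing $x$ with side in $[R,2R)$. For larger $R$ it is immediate.

Thus all these pairs are good for $f1_{5Q}/(C\langle f\rangle_{5Q,p})$, where we may assume the denominator is nonzero. Theorem 3 and Hölder's inequality give
$$\sum_Q|g|M_Qf\le C|Q|\langle f\rangle_{5Q,p}\langle g\rangle_{5Q,r'}+\sum_{Q'\in\mathcal C(Q)}\sum_{Q'}|g|M_{Q'}f .$$

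After a translation, choose a dyadic $Q$ containing the supports of $f$ and $g$, so large that $Mf=M_Qf$ on the support of $g$. Iterate the last inequality. For the cubes $Q'$ that arise, the sets $Q'\setminus\bigcup\mathcal C(Q')$ are disjoint and have size at least $|Q'|/2$. The cubes $5Q'$ therefore form the required sparse family.

**Necessity** (compare [K1]). For $f=1_{\{0\}}$, we have $M_Nf\approx N^{2-d}$ on $N\le|x|<2N$. So (1) forces $p\ge p_0$. For $f=1_{\{|y|=N\}}$, we have $M_Nf(0)=1$. So (1) forces $1\lesssim N^{d/r-2/p}$, that is, $r\le dp/2$.

For sparse bounds, pair these two functions with $g=1_{\{N\le|x|<2N\}}$ and $g=1_{\{0\}}$, respectively. Only cubes that contain $0$ and have side $\gtrsim N$ contribute. A sparse family has $O(1)$ such cubes in each dyadic range of side lengths. Since $p<r$, the resulting geometric series converge. They give $N^2\lesssim N^{d-d/p}$ and $1\lesssim N^{d/r-2/p}$, which again force (2). ∎
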